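\documentclass[12pt]{amsart}
\usepackage[a4paper,total={6in,8.6in}]{geometry}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\lf}{\mathfrak l}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\vac}{\mathbf 1}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Inverse reduction and distinguished orbits]{Inverse reduction of $\widehat{\mathfrak g}$ and distinguished nilpotent orbits}
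\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Semikhatov and Adamovi\'c realized the affine vertex algebra $V^k(\mathfrak{sl}_2)$ inside the tensor product of the Virasoro algebra and a half-lattice vertex algebra $\Pi$. This inverse Hamiltonian reduction has been extended to $\mathfrak{sl}_3$ and $\mathfrak{sl}_n$, and it has been expected to exist for every simple Lie algebra $\mathfrak g$.

We show that it does not, and we determine when it does. Let $k$ be irrational and let $N$ be the number of positive roots. There is a homomorphism from $V^k(\mathfrak g)$ to the principal $\mathcal W$--algebra tensored with $\Pi^{\otimes N}$ if and only if $\mathfrak g$ has type $A_n$, $B_2$ or $B_3$. Equivalently, the principal orbit must be the only distinguished nilpotent orbit. No conformality, grading or classical limit is assumed.

The proof passes to centres in characteristic $p$. These turn any such homomorphism into an algebraic gauge transformation from the generic connection to an oper. We then show that a non-principal distinguished orbit obstructs this gauge transformation.
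\end{abstract}

\maketitle

\section{Introduction}

Quantum Hamiltonian reduction produces from the affine vertex algebra $V^k(\g)$ a $\W$--algebra $\W^k(\g,\mathbb O)$ for each nilpotent orbit $\mathbb O$. Representation theory becomes easier as the orbit grows, and the principal $\W$--algebra $\W^k(\g)$ is the best understood. One therefore wants to reverse the reduction, and to build relaxed and logarithmic affine modules from $\W$--algebra modules and free fields.

We first recall what is known. Let $\cS$ be the $\beta\gamma$ vertex algebra and $\Pi\supset\cS$ the half-lattice vertex algebra. The basic example is the embedding $V^k(\mathfrak{sl}_2)\hookrightarrow\Vir\otimes\Pi$ of \cite{S,A}. Adamovi\'c, Creutzig and Genra \cite{ACG} took up the question of higher rank and treated $\mathfrak{sl}_3$. Combined with \cite{AKR}, their result realizes $V^k(\mathfrak{sl}_3)$ by $\W^k(\mathfrak{sl}_3)$ and three pairs of free fields. Fehily \cite{Fe} did the same for $\mathfrak{sl}_n$. Butson and Nair \cite{BN} treated all orbits in type $A$, for $\hbar$--adic algebras at generic level. In the other classical types several families of single steps are known \cite{FN,FKN}.

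The general expectation, see \cite[Section 2.2]{Fe} and the introductions of \cite{FFFN,FKN}, is that whenever $\mathbb O_1\subset\overline{\mathbb O}_2$ there is an embedding
\begin{equation}\label{expected}
\W^k(\g,\mathbb O_1)\hookrightarrow\W^k(\g,\mathbb O_2)\otimes\Pi^{\otimes m}\otimes\cS^{\otimes m'}.
\end{equation}
The free fields replace those lost in the reduction, so $2(m+m')=\dim\mathbb O_2-\dim\mathbb O_1$. This count is essential. With enough extra copies of $\Pi$, the Wakimoto realization gives embeddings that do not use $\W^k(\g,\mathbb O_2)$ at all.

\subsection{Free field realizations and distinguished orbits}

We settle the problem at irrational level for the affine vertex algebra and the principal orbit.

\begin{theorem}\label{main}
Let $\g$ be a simple Lie algebra with $N$ positive roots.
\begin{enumerate}
\item If $\g$ has type $A_n$, $B_2=C_2$ or $B_3$ and $k\ne-h^\vee$, there is an embedding $V^k(\g)\hookrightarrow\W^k(\g)\otimes\Pi^{\otimes N}$.
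\item If $\g$ has any other type and $k\in\C\setminus\Q$, there is no vertex algebra homomorphism $V^k(\g)\to\W^k(\g)\otimes\Pi^{\otimes N}$.
\end{enumerate}
\end{theorem}

Type $A$ in (1) is Fehily's theorem, and the main point is (2). Since $\cS\subset\Pi$, it excludes every mixture of $\beta\gamma$ and half-lattice factors. Embeddings \eqref{expected} can be composed, so we also get:

\begin{corollary}
Let $\g$ and $k$ be as in Theorem \ref{main}(2). Every increasing chain of orbits from zero to the principal orbit has a step for which \eqref{expected} does not exist.
\end{corollary}

A nilpotent element is distinguished if it lies in no proper Levi subalgebra. The subregular orbit is distinguished in types $C_n$ ($n\ge3$), $D_n$ ($n\ge4$) and the exceptional types. The orbit $[2n-3,3,1]$ is distinguished in $B_n$ for $n\geq4$. In the remaining types only the principal orbit is distinguished \cite{CM}. This explains the list. The proof of (2) consists of the following results.

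\begin{enumerate}
\item Any homomorphism as in Theorem \ref{main}, at irrational level, is generically \'etale on associated varieties (Theorem \ref{etale}).
\item It gives rise to a homomorphism of Poisson vertex algebras (Theorem \ref{classical}). The classical $\W$--algebra of the Langlands dual $\check\g$ appears as an extra factor on both sides.
\item Such a Poisson homomorphism makes the generic connection gauge equivalent to an oper over an \emph{algebraic} extension of its field of definition (Proposition \ref{gauge}).
\item This is impossible if $\g$ has a non-principal distinguished orbit (Theorem \ref{nooper}).
\end{enumerate}

The idea of obtaining Poisson maps from centres modulo $p$ is due, for Weyl algebras, to Tsuchimoto \cite{T} and to Belov-Kanel and Kontsevich \cite{BK}. The appearance of $\check\g$ in the centre at non-critical level is a theorem of Dhillon and Losev \cite{DL}. We prove the explicit form of it that we need. Step (4) contrasts with Arinkin's theorem \cite{Ar} that irreducible connections on algebraic curves have generic oper structures. Premet's disproof of the Gelfand--Kirillov conjecture \cite{P} is similar in spirit to Theorem \ref{main}(2). It concerns birational equivalence and does not decide our question. For example, it applies to $B_3$.

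\subsection{Outlook}

We do not exclude sporadic realizations at rational levels, but see Remark \ref{rational}. It would be interesting to decide whether they exist. We also expect that \eqref{expected} is impossible at irrational level whenever some distinguished orbit lies above $\mathbb O_1$ but not above $\mathbb O_2$. This is not proved here.

\subsection{Organization}

Section \ref{real} recalls free field realizations and proves Theorem \ref{main}(1). Section \ref{var} treats associated varieties. Section \ref{centres} computes centres in characteristic $p$, and Section \ref{class} uses them to reach the classical problem. Section \ref{opers} establishes the obstruction and completes the proof.

\section{Realizations of the universal affine VOA $V^k(\g)$}\label{real}

\subsection{Notation}

Let $G$ be the adjoint group of $\g$, $B$ a Borel subgroup, and $\h\subset\mathfrak b$ a Cartan subalgebra of dimension $r$. We identify $\g$ with $\g^*$ by the form for which long roots have square length $2$. The simple coroots are $h_i=d_i\alpha_i$. Put
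\[
V=V^k(\g),\qquad\kappa=k+h^\vee\ne0,\qquad\kappa_i=d_i\kappa.
\]
Let $\pi$ be the Heisenberg vertex algebra of $\h$ with $h_{(1)}h'=\kappa(h|h')$. Write $\pi=\pi_i\otimes\pi_i^\perp$, where $\pi_i$ is generated by $h_i$. In $\cS$ we have $\beta_{(0)}\gamma=\vac$, and $\Pi$ is obtained by adjoining $\gamma^{-1}$. Set
\[
\M_0=\pi\otimes\cS^{\otimes N}\subset\M=\pi\otimes\Pi^{\otimes N}.
\]
We regard their elements as Laurent polynomials in the generators and their divided derivatives $\partial^{(n)}u=u_{(-n-1)}\vac$. The \emph{weights} of $h,\beta_j,\gamma_j$ are $1,1,0$, and $\partial$ raises the weight by one. The $j$-th \emph{charge} is $1$ on $\gamma_j$, $-1$ on $\beta_j$, and zero on the other generators. A subspace of given weight and charges is finite-dimensional.

The Li filtration $F^qU$ of a vertex algebra $U$ is spanned by the normally ordered monomials with at least $q$ derivatives \cite{Li}. Over any base ring,
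\begin{equation}\label{Li}
(F^q)_{(n)}F^{q'}\subset F^{q+q'-n-1},\qquad (F^q)_{(n)}F^{q'}\subset F^{q+q'-n}\quad\text{if }n\ge0.
\end{equation}
The associated variety is $X_U=\operatorname{Spec}(U/F^1U)$. For affine and free field algebras, $\gr^FU$ is the ring $\cO(JX_U)$ of functions on the arc space.

\subsection{Wakimoto and Miura realizations}

We use the following standard facts.

\smallskip
\noindent(W1) \cite[Chapters 6, 7]{F}. Let $\mathfrak p=\lf\oplus\mathfrak u$ be a parabolic subalgebra and $\mathfrak z$ the centre of $\lf$. There is a weight-preserving embedding
\[
V\hookrightarrow V_\lf=\pi_{\mathfrak z}\otimes V'_\lf,\qquad V'_\lf=V([\lf,\lf])\otimes\cS^{\otimes\dim\mathfrak u}.
\]
Here $V([\lf,\lf])$ is a universal affine vertex algebra whose shifted levels are positive rational multiples of $\kappa$. The variety $X_{V_\lf}$ is the part of $G\times^P\mathfrak p$ over the big cell. It maps to $\g$ by $(g,x)\mapsto\Ad_gx$, and the currents of $\lf$ give the $\lf$--component of $x$.

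For $\lf=\h$ this is the Wakimoto embedding $V\subset\M_0$. It respects the root lattice gradings, sends $e_i$ into $\cS^{\otimes N}$, and sends $h\in\h$ into $h+\cS^{\otimes N}$. It factors through the embeddings for minimal parabolics:
\[
V\subset V_i=V^{\kappa_i-2}(\mathfrak{sl}_2)\otimes\pi_i^\perp\otimes\cS^{\otimes(N-1)}\subset\M_0.
\]
The second inclusion induces the natural map of varieties. After an automorphism of $\cS^{\otimes N}$, it is given by the Wakimoto embedding of $\mathfrak{sl}_2$. For $\g=\mathfrak{sl}_2$, with $h=h_1\in\pi$, we have $e\mapsto\beta$ and
\begin{equation}\label{sug}
L_{sug}\mapsto\frac{h^2}{4\kappa}-\frac{\partial h}{2\kappa}+\beta\,\partial\gamma.
\end{equation}

\smallskip
\noindent(W2) \cite[Chapter 15]{FB}. The Miura embedding $\W^k(\g)\subset\pi$ has image in $\Vir_i\otimes\pi_i^\perp$ for each $i$, where $\Vir_i\subset\pi_i$ is generated by
\begin{equation}\label{vir}
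\frac{h_i^2}{4\kappa_i}+\Big(\frac12-\frac1{2\kappa_i}\Big)\partial h_i.
\end{equation}

\smallskip
\noindent(W3) \cite{G}. Fix a good grading for $f\in\mathbb O$. The vertex algebra $\W^k(\g,\mathbb O)$ does not depend on this choice \cite{AKM}. Let $N_0$ be the maximal unipotent subgroup of the degree zero Levi subgroup. At every level, $\W^k(\g,\mathbb O)$ embeds in $\pi\otimes\cS^{\otimes\dim N_0}\otimes\Phi(\g_{1/2})$, where $\Phi(\g_{1/2})$ is the $\beta\gamma$ system of the symplectic space $\g_{1/2}$. For $k$ an indeterminate, the image is the joint kernel of the operators $\int P_i\,\mathrm e^{-\alpha_i/\kappa}\,dz$. According as $\alpha_i$ has degree $0$, $\frac12$ or $1$, the field $P_i$ is the vector field of right multiplication by $e_i$ on $N_0$, the field $\Phi(\Ad_ne_i)$, or the function $(f|\Ad_ne_i)$ of $n\in N_0$.

\subsection{The cases $B_2$ and $B_3$}

We follow the method of \cite{ACG,Fe} and change the free fields by the following embeddings.
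\begin{itemize}
\item[(a)] Replace a pair $(\beta,\gamma)$ by $(\gamma,-\beta)$, invert one member of a pair, or adjoin a square root of an inverted member. The result is again $\cS$ or $\Pi$.
\item[(b)] Apply $\exp Q_{(0)}$, where $Q$ is a Laurent polynomial in mutually commuting generators whose conjugates have not been inverted. This shifts the conjugates by the partial derivatives of $Q$.
\item[(c)] Rescale $(\beta,\gamma)\mapsto(t^{-1}\beta,t\gamma)$, where $t$ is the invertible generator of another pair. Put $c=t^{-1}\partial t$, and let $d$ be the self-commuting Heisenberg field of that pair with $d_{(0)}t=t$. The rescaling extends to an automorphism by $d\mapsto d-{:}\gamma\beta{:}+\frac12c$.
\item[(d)] Remove from each $P_i$ a factor $t_i$ which is a monomial in invertible generators. This replaces $\alpha_i$ by $\alpha_i-\kappa\,t_i^{-1}\partial t_i$. It extends to an isometry of the space of Heisenberg fields fixing all the $c$'s, and hence to an automorphism.
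\end{itemize}
For example, (a) and (d) give the embedding of \cite{S,A} in the form
\begin{equation}\label{sl2}
V^k(\mathfrak{sl}_2)\subset\Vir\otimes\widetilde\Pi\subset\widetilde\pi\otimes\widetilde\Pi=\pi\otimes\cS[\beta^{-1}],
\end{equation}
where $\widetilde\pi$ is generated by $\widetilde h=h-\kappa\,\beta^{-1}\partial\beta$.

\begin{proof}[Proof of Theorem \ref{main}(1)]
Type $A$ is \cite{Fe}. Let $\g=\mathfrak{so}_{2n+1}$ with $n=2,3$, and first let $k$ be an indeterminate. It suffices to transform the screening operators of one orbit into those of a larger orbit, with the remaining pairs decoupled.

\emph{From zero to $[3,1^{2n-2}]$.} Write the maximal unipotent subgroup as the product of the abelian nilradicals $\C^{2n-1},\C^{2n-3},\dots,\C$. Let $(y_+,\vec y,y_-)$ be the $\beta$--fields of the first factor and $\vec\gamma$ the coordinates of the second. Then
\[
P_1=y_++\vec y\cdot\vec\gamma-\tfrac12y_-\,\vec\gamma\cdot\vec\gamma.
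\]
For $n=2$ we have $P_2=\beta$. For $n=3$,
\[
P_2=\beta_++\gamma_3\beta_0-\tfrac12\gamma_3^2\beta_-,\qquad P_3=\beta_3,
\]
where $(\beta_+,\beta_0,\beta_-)$ is conjugate to $\vec\gamma$. The screening operators of $[3,1^{2n-2}]$ are obtained by replacing $y$ with any constant non-isotropic vector.

Invert $y_-$. Shift $\vec\gamma$ by $\vec y/y_-$, and then shift $y_+$ by $-\vec y\cdot\vec y/2y_-$. This gives $P_1=y_+-\frac12y_-\vec\gamma\cdot\vec\gamma$ and leaves the other $P_i$ unchanged. Now invert $y_+$, rescale $\vec\gamma$ by $(y_+/y_-)^{1/2}$ and apply (d). We obtain $y=(1,0,1)$, as required.

\emph{From $[3,1^4]$ to $[3,3,1]$.} Choose the constant vector so that $P_1=\gamma_0$. Invert $\beta_\pm$, rescale $\gamma_3$ by $(\beta_+/\beta_-)^{1/2}$ and $\beta_0$ by $(\beta_+\beta_-)^{1/2}$, and apply (d). With $\beta_1=\gamma_0$ and $\gamma_1=-\beta_0$ we get
\[
(P_1,P_2,P_3)=(\beta_1,\ 1-\tfrac12\gamma_3^2-\gamma_1\gamma_3,\ \beta_3).
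\]
These are the fields of (W3) for the grading $(0,1,0)$. The element $f\in\g_{-1}=\C^2\otimes\C^3$ is given by the vectors $(1,0,1)$ and $(0,-1,0)$. They span a non-degenerate plane, so $f$ has type $[3,3,1]$.

\emph{From $[3,3,1]$ to $[5,1,1]$.} This step is due to \cite{FKN}. The good grading $(1,0,\frac12)$ gives the fields $(1,\beta,\beta'+\gamma\gamma')$. Operation (b) with $Q=\frac12\gamma\gamma'^2$ turns them into $(1,\beta-\frac12\gamma'^2,\beta')$. Inverting $\beta$ and using (c) and (d) gives $(1,1-\frac12\gamma'^2,\beta')$. These are the fields of $[5,1,1]$ for the grading $(1,1,0)$.

\emph{From $[2n-1,1,1]$ to the principal orbit.} This is \cite[Theorem 3.2]{FN}. The good grading $(0,1,\dots,1)$ gives $(\beta,1,\dots,1)$. Invert $\beta$ and apply (d).

All operations are defined over $\C[\kappa^{\pm1}]$. The realizations in (W3) remain injective at each level, so their images are saturated submodules. The inclusions therefore specialize to every $\kappa\ne0$.
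\end{proof}

\section{Associated varieties of free field realizations}\label{var}

In this section $k\notin\Q$, so $V$ and all the $V_\lf$ are simple.

\begin{theorem}\label{etale}
For every homomorphism $\phi\colon V\to\M$, the induced map $\psi\colon X_\M\to\g$ is generically \'etale.
\end{theorem}

\subsection{Completions}

Let $U$ be one of $V,V_\lf,\M$, and let $y\in X_U$. For a generator $u$, give $u-u(y)$ degree $1$, and give $\partial^{(m)}u$ degree $3m+1$ for $m\geq1$. Let $I^j$ be the span of the monomials of degree at least $j$. In $\M$ we also allow factors $\gamma^{-1}$, counted with degree zero. Then $I^1$ is the preimage of the maximal ideal of $y$, and
\[
(I^i)_{(n)}I^j\subset I^{i+j-3n-3},\qquad(I^i)_{(n)}I^j\subset I^{i+j-3n-2}\quad\text{if }n\ge0.
\]
For the modes of $u-u(y)$ this follows from the commutation relations. The general case follows by induction from the formula for the modes of a normally ordered product.

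Thus $\gr^IU$ is a Poisson vertex algebra. By the PBW theorem it is the algebra of differential polynomials on the tangent space at $y$. All products extend to the completion $\widehat U$. Homomorphisms respect the filtrations at corresponding points. A homomorphism which is \'etale at $y$ induces an isomorphism on $\gr^I$, and hence on completions.

In $\gr^I\M$ the Heisenberg variables are Poisson central, because $h_{(n)}$ lowers the degree by only $3n-2$. In this section the \emph{symbol} of an element of $\widehat\M$ is its lowest degree part.

\subsection{Partitions}

Call an $m$--tuple of partitions of $\lfloor w/m\rfloor$ \emph{short} if each partition has at most $w^{2/3}$ parts. By the theorems of Hardy--Ramanujan and Erd\H os--Lehner \cite{EL}, the number of short $m$--tuples is
\begin{equation}\label{count}
\exp\big((c\sqrt m+o(1))\sqrt w\big),\qquad w\to\infty,
\end{equation}
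for an absolute constant $c>0$. The same estimate holds for the number of all $m$--tuples of total size at most $w+o(w)$.

Given $v_1,\dots,v_m\in V$, a short tuple $(\mu_{ij})$ defines a \emph{short monomial} $\prod_{i,j}(v_i)_{(-\mu_{ij})}\vac$. It has $o(w)$ factors. So both it and its image under $\phi$ have weights at most $w+o(w)$, and the image has charges $o(w)$.

\begin{lemma}\label{full}
For any $y\in X_\M$, the differential algebra $\cG$ spanned by the symbols of elements of $\phi(V)$ has differential transcendence degree $\dim\g=2N+r$.
\end{lemma}

\begin{proof}
Otherwise one generator $u$ of $\gr^I\M$ is differentially transcendental over $\cG$. Then elements of $\cG$ which are linearly independent over $\C$ remain so over $\C[u,\partial u,\dots]$.

Consider the span of the short monomials in a basis of $\g$. Since $\phi$ is injective, the symbols of the elements of its image span a space whose dimension is \eqref{count} with $m=\dim\g$. These symbols contain at most $w+o(w)$ derivatives. They also have polynomial degree $O(w)$, since clearing negative powers of the $\gamma_j$ changes a symbol only by a scalar. The number of such monomials in the generators other than $u$ is bounded by \eqref{count} with $m=\dim\g-1$. This is a contradiction.
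\end{proof}

\begin{proof}[Proof of Theorem \ref{etale}]
Choose $y$ such that the centralizer $\lf$ of the semisimple part of $\psi(y)$ has minimal dimension. Choose a parabolic $\mathfrak p$ with Levi factor $\lf$. The map $G\times^P\mathfrak p\to\g$ is \'etale at $(1,\psi(y))$. Hence $\phi$ extends to a map
\[
\phi'\colon V_\lf\to\widehat{V_\lf}\cong\widehat V\to\widehat\M
\]
preserving all products. It is injective because $V_\lf$ is simple.

\emph{Step 1.} Let $\cG'$ be spanned by the symbols of $\phi'(V'_\lf)$. We show that its differential transcendence degree is at most $2N$.

The derivative-free part of $\phi'$ gives an element $x\in\mathfrak p(\widehat\cO_y)$ conjugate to $\psi$. The operator $\ad x$ is invertible on $\mathfrak u$ and on $\g/\mathfrak p$. By the choice of $y$, it has the eigenvalue zero with multiplicity $\dim\lf$. So the $[\lf,\lf]$--component of $x$ is nilpotent.

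Let $L'$ be the conformal vector of $V'_\lf$. It follows that $\phi'(L')$ has no derivative-free part. Therefore $\phi'(L')$ is the sum of a total derivative and an element of $I^5$. Its zero mode induces a derivation $\eta$ of $\gr^I\M$. This derivation kills the Heisenberg variables and their derivatives, and equals $\partial$ on $\cG'$.

Suppose that $\sum g_iQ_i=0$, where the $g_i\in\cG'$ are linearly independent and the $Q_i$ are differential polynomials in the Heisenberg variables. Applying $\eta^j$ gives $\sum(\partial^jg_i)Q_i=0$ for all $j$. The Wronskian of the $g_i$ is nonzero, so all $Q_i$ vanish. Thus the $r$ Heisenberg variables are differentially independent over $\cG'$, which proves the claim.

\emph{Step 2.} We show that $\lf$ is a Cartan subalgebra. By Step 1 and Lemma \ref{full}, there are $v_1,\dots,v_r\in V$ whose images have symbols differentially independent over $\cG'$. Let $u_1,\dots,u_m$ be the short monomials in them. The symbols of the $\phi(u_j)$ are linearly independent over $\cG'$. Taking lowest degree terms, we see that the map
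\[
(V'_\lf)^m\to V_\lf,\qquad(b_j)\mapsto\sum(b_j)_{(-1)}u_j,
\]
is injective. Its image lies in $E\otimes V'_\lf$, where $E\subset\pi_{\mathfrak z}$ is the part of weight at most $w+o(w)$.

If $\dim\mathfrak z<r$, then by \eqref{count} we can fix $w$ with $m>\dim E$. Let $\nu(j)$ be the dimension of the part of $V'_\lf$ with weight and absolute charges at most $j$. Injectivity gives $m\,\nu(j)\le\dim E\cdot\nu(j+C)$ for a constant $C$ and all $j$. Then $\nu$ grows exponentially, contrary to the PBW theorem. Hence $\dim\mathfrak z=r$.

\emph{Step 3.} Now $V_\lf=\M_0$. Write $\bar u\in\widehat\cO_y$ for the derivative-free part of $\phi'(u)$. The functions $\bar\beta_j,\bar\gamma_j$ have canonical Poisson brackets. So they are coordinates along the symplectic leaves of $X_\M$, which have dimension $2N$. Each $\bar h$ commutes with them, and therefore depends only on the Heisenberg coordinates.

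Compute the derivative-free part of $\phi'(h)_{(1)}\phi'(h')=\kappa(h|h')\vac$ by Wick's theorem. Only the single contractions of $\bar h$ with $\bar h'$ contribute, since every other singular term without derivatives has a pole of order at least three. Thus $(d\bar h|d\bar h')=(h|h')$. So the differentials of $\bar h_i,\bar\beta_j,\bar\gamma_j$ are independent, and $\psi$ is \'etale at $y$.
\end{proof}

\section{Centres in characteristic $p$}\label{centres}

\subsection{Classical algebras}

Fix nonzero scalars $s,\check s$. Let $\mathsf V,\mathsf H,\check{\mathsf H},\mathsf P$ be the Poisson vertex algebras generated, respectively, by $\g$, by $a(h)$, by $b(h)$ (linear in $h\in\h$), and by $\mathsf B_j,\Gamma_j^{\pm1}$ ($1\le j\le N$), with
\begin{align*}
\{x_\lambda y\}&=[x,y]+s(x|y)\lambda,&\{a(h)_\lambda a(h')\}&=s(h|h')\lambda,\\
\{\mathsf B_i{}_\lambda\Gamma_j\}&=\delta_{ij},&\{b(h)_\lambda b(h')\}&=\check s(h|h')\lambda.
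\end{align*}
Weights and charges are defined as before. Put
\[
T_i=\frac{a(h_i)^2}{4d_is}+\frac12\partial a(h_i),\qquad\check T_i=\frac{d_i\,b(\alpha_i)^2}{4\check s}-\frac12\partial b(\alpha_i).
\]
Let $\mathsf H_i$ be the differential subalgebra generated by $T_i$ and the $a(h)$ with $h\perp h_i$. Define $\check{\mathsf H}_i$ in the same way. In the variables $a/s$ and $-b/\check s$, the elements $T_i$ and $\check T_i$ are multiples of the rank one Miura expressions for the root $\alpha_i$ and the coroot $h_i$. By the Feigin--Frenkel description of the Miura map \cite[Section 8.2]{F}, in characteristic zero
\begin{equation}\label{clW}
\mathsf W=\bigcap_i\mathsf H_i,\qquad\check{\mathsf W}=\bigcap_i\check{\mathsf H}_i
\end{equation}
are the classical principal $\W$--algebras of $\g$ and $\check\g$. Fix homogeneous free generators $\check w_1,\dots,\check w_r$ of $\check{\mathsf W}$ with rational coefficients in $b/\check s$.

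\subsection{Poisson brackets on centres}

For the rest of this section $p$ is a sufficiently large prime and $\F=\overline\F_p$. We take $\kappa$ in the Witt ring of $\F$, with reduction \emph{outside $\F_p$}. All algebras and the maps in (W1) and \eqref{sl2} are taken over this ring. Statements about centres refer to their reductions modulo $p$. Put
\[
s=\kappa^p-\kappa=k^p-k,\qquad\check s=\kappa^{-p}-\kappa^{-1}.
\]
Both are nonzero in $\F$.

Let $Z(U)$ be the centre of $U/pU$. For $z,z'\in Z(U)$ with lifts $\tilde z,\tilde z'$, and $n,m\ge0$, set
\[
\delta_n(z)z'=-\tfrac1p\,\tilde z_{(n)}\tilde z'\bmod p,\qquad z_{[m]}=\delta_{pm+p-1}(z).
\]
This does not depend on the lifts. It is preserved by homomorphisms over the Witt ring which map centre to centre. The operations $\delta_n$ inherit sesquilinearity and skew-symmetry from $U$, written with divided powers of $\partial$. They satisfy the Leibniz rule by the commutator formula, since non-negative modes kill central elements.

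For $h$ in the $\F_p$--span of the coroots, put $x(h)=h_{-1}^p\vac$ and $y(h)=h_{-p}\vac$. Extend both linearly.

\begin{lemma}\label{iota}
The operator $\partial^{(p)}$ is a derivation of $Z(\M)$. Define a homomorphism of differential algebras $\iota\colon\mathsf H\otimes\check{\mathsf H}\otimes\mathsf P\to(Z(\M),\partial^{(p)})$ by
\[
a\mapsto x-y,\qquad b\mapsto\kappa^{-p}x-\kappa^{-1}y,\qquad\mathsf B_j\mapsto\beta_j^p,\qquad\Gamma_j\mapsto\gamma_j^p.
\]
It multiplies weights and charges by $p$, and maps the part of weight $<p$ bijectively onto the part of weight $<p^2$. Moreover $\iota(u_{(m)}v)=\iota(u)_{[m]}\iota(v)$ if the weights of $u$ and $v$ have sum less than $p$.
\end{lemma}

\begin{proof}
The non-negative modes of $\beta_j,\gamma_j$ act as partial derivatives. The mode $h_n$ acts as $n\kappa$ times a partial derivative. Hence $Z(\M)$ is generated by the $p$-th powers and the $h_{-pm}\vac$. These generators are $\gamma_j^{-p}$ and the images of $x,y,\beta_j^p,\gamma_j^p$ under the $\partial^{(pm)}$. The only relations express $(h_{-pm}\vac)^p$ as another generator, and they have weight at least $p^2$. By Lucas' theorem, $\partial^{(j)}$ kills the generators for $p\nmid j$, and $(\partial^{(p)})^m=m!\,\partial^{(pm)}$. This proves all assertions but the last.

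In the operator product of two $p$-th powers, $j$ contractions come with the factor $\binom pj^2j!$. This is divisible by $p^2$ for $0<j<p$, and is congruent to $-p$ for $j=p$. Also $(\partial^{(p-1)}h)_{(n)}=\binom n{p-1}h_{n-p+1}$. Hence, up to skew-symmetry, the only nonzero $\delta_n$ among $x,y,\beta_j^p,\gamma_j^p$ are
\[
(\beta_j^p)_{[0]}\gamma_j^p=1,\qquad x(h)_{[1]}x(h')=\kappa^p(h|h'),\qquad y(h)_{[1]}y(h')=-\kappa(h|h').
\]
These give the brackets of $a,b,\mathsf B_j,\Gamma_j$. All other values follow from the Leibniz rule, sesquilinearity and skew-symmetry. Since $\binom{pm+p-1}{pj}\equiv\binom mj$, these rules become the Poisson vertex algebra axioms for $z_{[m]}$ and $\partial^{(p)}$.
\end{proof}

\begin{lemma}\label{ctoc}
Let $\phi\colon V\to\M$ be a homomorphism whose map of associated varieties is generically \'etale modulo $p$. Then $\phi(Z(V))\subset Z(\M)$. In particular $Z(V)\subset Z(\M_0)$ under the Wakimoto map.
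\end{lemma}

\begin{proof}
Suppose that $z\in\phi(Z(V))$ is not central. Let $d$ be the largest integer such that $z_{(j)}u\in F^{d-j}$ for all $j\ge0$ and all generators $u$ of $\M$. The commutator formula and \eqref{Li} show that $z_{(m)}F^q\subset F^{q+d-m}$ for $m\ge0$. They also show that $z_{(m)}$ induces a derivation of $\cO(JX_\M)$. By the choice of $d$, one of these derivations is nonzero.

This derivation kills $\partial^{(n)}\bar v$ for all $n$, where $\bar v\in\cO(X_\M)$ is the image of $v\in\g$. For $n\ge1$,
\[
\partial^{(n)}\bar v=\sum_u\frac{\partial\bar v}{\partial u}\,\partial^{(n)}u+(\text{terms involving only lower derivatives}).
\]
The matrix $(\partial\bar v/\partial u)$ has nonzero determinant. By induction on $n\geq0$, the derivation kills every $\partial^{(n)}u$. This is a contradiction.
\end{proof}

\subsection{The $p$--centre}

The affine Lie algebra over $\F$ is restricted, with $(u_n)^{[p]}=(u^{[p]})_{pn}$ and $K^{[p]}=K$; see \cite{AW}. The map $\xi(X)=X^p-X^{[p]}$ is $p$--linear and takes central values in the enveloping algebra. For $u$ in a Chevalley basis put $\xi_u=\xi(u_{-1})\vac\in Z(V)$, and extend linearly. The first part of the next lemma is an affine version of a computation of Kac and Radul \cite{KR}.

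\begin{lemma}\label{pcentre}
Under the operations $z_{[m]}$, the elements $\xi_u$ satisfy the relations of $\mathsf V$. Their Wakimoto images lie in $\iota(\mathsf H\otimes\mathsf P)$.
\end{lemma}

\begin{proof}
Let $e$ be a root vector and $u$ any element of the Chevalley basis. The modes of $e$ commute, and the field of $e_{-1}^p\vac$ is $e(z)^p$. Each monomial in a non-negative mode of this field contains a non-negative mode of $e$. Unless the monomial is a $p$-th power, its coefficient is divisible by $p$. So on the centre,
\[
(\xi_e)_{[m]}=-e_m^p/p=e_m^p/p!.
\]
This is the coefficient of $\epsilon^p$ in $\exp(\epsilon e_m)$.

The automorphism $g=\exp(\epsilon\ad e_m)$ commutes with the $p$--operation on $u_{-1}$. Indeed, the difference is a multiple of $K$. By homogeneity it can be nonzero only if $e_m$ and $u_{-1}$ have opposite roots. In that case they generate a restricted $\mathfrak{sl}_2$, in which the assertion holds. Therefore $\exp(\epsilon e_m)\xi_u=\xi(gu_{-1})\vac$. By $p$--linearity,
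\[
(\xi_e)_{[m]}\xi_u=\xi([e_m,u_{-1}])\vac=\delta_{m,0}\,\xi_{[e,u]}+\delta_{m,1}(k^p-k)(e|u)\vac.
\]
The remaining brackets follow from skew-symmetry and from the Heisenberg computation in Lemma \ref{iota}, with $k$ in place of $\kappa$.

Write $Z_0=Z(\cS^{\otimes N})$. By (W1) and Lemma \ref{ctoc}, we have $\xi_{e_i}\in Z_0$ and $\xi_{h_i}\in\iota(a(h_i))+Z_0$. The element $\xi_{f_i}$ has weight $p$ and root degree $-p\alpha_i$. So it lies in $\iota(\Gamma_{\alpha_i}c_i)+Z_0$, with $c_i$ linear in $a$ and $b$. The relation $(\xi_{e_i})_{[0]}\xi_{f_i}=\xi_{h_i}$ shows that $c_i$ is a multiple of $a(h_i)$. The $e_i$ and $f_i$ generate $\g$, so no $\xi_u$ involves $b$.
\end{proof}

\subsection{The case $\g=\mathfrak{sl}_2$}

We drop the index $i$ and write $h$ for the coroot. Put $x_n=\partial^{(pn)}x(h)=h_{-n-1}^p\vac$ and $y_n=\partial^{(pn)}y(h)=h_{-pn-p}\vac$.

\begin{lemma}\label{rankone}
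We have:
\begin{enumerate}
\item $\iota(\check T)$ lies in the Wakimoto image of $V$.
\item The commutative algebra $\Vir\cap Z(\pi)$ is generated by the elements $\partial^{(pn)}\iota(T)$ and $\partial^{(pn)}\iota(\check T)$, $n\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=h^2/4\kappa+\rho\,\partial h$. On $\pi$ we have $L_{-2}=q+D$, where $q$ is multiplication by $h_{-1}^2/4\kappa+\rho h_{-2}$ and $D$ is the derivation $h_{-n}\mapsto nh_{-n-2}$. Jacobson's formula gives $L_{-2}^p\vac=q^p+D^{p-1}q$. By Wilson's theorem, $D^{p-1}h_{-2}=-h_{-2p}$. Next, $D^jh_{-1}=(2j-1)!!\,h_{-2j-1}$ vanishes for $j>(p-1)/2$. So only the middle term of the Leibniz formula survives in
\[
D^{p-1}h_{-1}^2=(-1)^{(p-1)/2}\big((p-2)!!\big)^2h_{-p}^2=-h_{-p}^2.
\]
Thus
\begin{equation}\label{Lp}
L_{-2}^p\vac=\frac{x_0^2}{4\kappa^p}-\frac{y_0^2}{4\kappa}+\rho^px_1-\rho y_1
=\iota\Big(\frac{a^2}{4s}+\frac{b^2}{4\check s}\Big)+\rho^px_1-\rho y_1.
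\end{equation}
The same method applies to $L=\beta\,\partial\gamma$. Here $D^j\beta=(2j-1)!!\,\partial^{(2j)}\beta$ and $D^j\partial\gamma=(2j+1)!!\,\partial^{(2j+1)}\gamma$. So $D^{p-1}q=0$, and $L_{-2}^p\vac=\iota(\mathsf B\,\partial\Gamma)$.

(1) The gradings and the relations of Lemma \ref{pcentre} force
\[
\xi_e=\iota(\mathsf B),\qquad\xi_h=\iota(a-2\mathsf B\Gamma),\qquad\xi_f=\iota(a\Gamma-\mathsf B\Gamma^2+s\,\partial\Gamma).
\]
Together with \eqref{sug} and \eqref{Lp}, this gives
\[
\iota(\check T)=(L_{sug})_{-2}^p\vac-s^{-1}\big(\xi_e\xi_f+\tfrac14\xi_h^2\big).
\]

(2) Let $c=\beta^{-1}\partial\beta$. On functions of $\beta$ and its derivatives, $(\partial+c)^p=\beta^{-1}\partial^p\beta=0$. By Jacobson's formula, $c^p=\partial^{(p-1)}c$. Hence $\iota(b)$ does not change when $h$ is replaced by $\widetilde h=h-\kappa c$. By (1) and \eqref{sl2}, the element $\iota(\check T)$ formed from $\widetilde h$ lies in $\widetilde\pi\cap(\Vir\otimes\widetilde\Pi)=\Vir$. Identifying $\widetilde\pi$ with $\pi$, we get $\iota(\check T)\in\Vir$. By \eqref{vir} and \eqref{Lp}, also $\iota(T+\check T)\in\Vir$.

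For the reverse inclusion we compare leading terms with respect to polynomial degree. Write $\ell(z)=\sum\ell_nz^n=(\sum_{n\geq0}h_{-n-1}z^n)^2$. The leading terms of elements of $\Vir$ lie in the polynomial ring $\F[\ell_0,\ell_1,\dots]$. Put
\[
X_n=\sum_ix_ix_{n-i}=\ell_n^p,\qquad Y_n=\sum_ix_iy_{n-i}=[z^{pn+p-1}]\,\ell(z)^{(p+1)/2}.
\]
Since $\kappa^{p-1}\ne1$, suitable linear combinations of $\partial^{(pn)}\iota(T)$ and $\partial^{(pn)}\iota(\check T)$ have leading terms $X_n$ and $Y_n$. By induction on the degree, it suffices to prove that
\[
\F[\ell]\cap\F[x,y]=\F[X,Y].
\]

Let $\sigma$ lie in the left side. We have $\F[x,y]\subset\F[X,Y,x_0^{\pm1}]$, and $\sigma$ is invariant under $h\mapsto-h$. So for some $m\ge0$,
\[
X_0^m\sigma=\sum_ec_e(X)Y^e.
\]
All exponents $e_n$ can be taken less than $p$, because $Y_n^p\in\F[X]$. Choose $m$ minimal and suppose that $m>0$. Modulo $\ell_0$ we have
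\[
Y_n=\tfrac12\ell_1^{(p-1)/2}\ell_{pn+(p-1)/2}+(\text{a polynomial in earlier }\ell_j).
\]
So after inverting $\ell_1$, the $Y_n$ form part of a coordinate system. The monomials $Y^e$ are therefore linearly independent over $p$-th powers, modulo $\ell_0$. It follows that $X_0$ divides every $c_e$, contrary to minimality.
\end{proof}

\subsection{The dual $\W$--algebra}

We return to arbitrary $\g$. The following is the form of the result of \cite{DL} that we need.

\begin{lemma}\label{HC}
The Wakimoto map is injective modulo $p$, and its image contains $\iota(\check w_1),\dots,\iota(\check w_r)$. These elements therefore belong to $Z(V)$.
\end{lemma}

\begin{proof}
We work over $\F$. Put $X_0=X_{\M_0}$ and $X_i=X_{V_i}$. The maps $X_0\to X_i\to\g$ are generically \'etale. So the PBW monomials of $V$ and of $V_i$ have linearly independent images in $\gr^F\M_0$. Thus $V$ and $V_i$ embed in $\M_0$, with associated graded algebras $\cO(J\g)$ and $\cO(JX_i)$.

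By \eqref{clW} and Lemma \ref{rankone}(1), applied with $\kappa_i$, each $\iota(\check w_j)$ lies in every $V_i$. We claim that $\bigcap_iV_i=V$. The Li filtration is finite in each weight, so it suffices to show that $\bigcap_i\cO(JX_i)=\cO(J\g)$.

An element of this intersection is uniquely a polynomial in the positive order jets of the linear coordinates of $\g$, with coefficients in $\F(X_0)$. This field is Galois over $\F(\g)$, with the Weyl group as Galois group, and $\F(X_i)$ is the fixed field of the $i$-th simple reflection. So the coefficients lie in $\F(\g)$. They are regular on the image of the \'etale locus of each $X_i\to\g$. It remains to see that these images meet every prime divisor of $\g$.

A general point of a component of the discriminant is conjugate to an element whose semisimple part has as centralizer the Levi subalgebra of some $\alpha_i$. It lies in the image of the \'etale locus of $X_i$. The equation of any other prime divisor pulls back to a non-constant function on the affine space $X_0$. Its zero set is not contained in the divisors $\alpha=0$, because these dominate components of the discriminant. So it meets the \'etale locus of $X_0\to\g$, over which all the maps are \'etale.
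\end{proof}

\section{Classical realizations}\label{class}

\begin{theorem}\label{classical}
Let $k\notin\Q$, and assume that there is a homomorphism $V\to\W^k(\g)\otimes\Pi^{\otimes N}$. Then for some $s,\check s\in\C^\times$ there is a homomorphism of complex Poisson vertex algebras
\[
\Psi\colon\mathsf V\otimes\check{\mathsf W}\to\mathsf W\otimes\check{\mathsf W}\otimes\mathsf P.
\]
\end{theorem}

\begin{proof}
Composing with the Miura map gives $\phi\colon V\to\M$. Its image lies in $\Vir_i\otimes\pi_i^\perp\otimes\Pi^{\otimes N}$ for each $i$. By Theorem \ref{etale}, the Jacobian of the map of associated varieties is nonzero.

These factorizations, and the maps in (W1) and \eqref{sl2}, are determined by finitely many coefficients. Choose a finitely generated ring $R\subset\C$ containing these coefficients, $\kappa^{\pm1}$, and the inverse of a nonzero coefficient of the Jacobian. After localizing, $R$ is smooth over $\Z$.

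For infinitely many $p$ there is a homomorphism $R\to\overline\F_p$ sending $\kappa$ outside $\F_p$. Indeed, the image of $\operatorname{Spec}R$ contains a dense open subset of $\operatorname{Spec}\Z[\kappa]$. This settles the case of transcendental $\kappa$. If $\kappa$ is algebraic, then $\Q(\kappa)\ne\Q$ has infinitely many primes of residue degree greater than one, by Chebotarev's theorem. By smoothness, each such homomorphism lifts to the Witt ring. So Section \ref{centres} applies when $p$ is large.

By Lemmas \ref{iota}, \ref{pcentre} and \ref{HC}, the elements $\xi_u$ and $\iota(\check w_j)$ of $Z(V)$ satisfy the bracket relations of the generators of $\mathsf V\otimes\check{\mathsf W}$. The two families commute because the $\xi_u$ do not involve $b$. By Lemma \ref{ctoc}, their images under $\phi$ lie in $Z(\M)$ and satisfy the same relations.

Let $C\geq1$ bound the weights and absolute charges occurring in $\phi(\g)$. Then $\phi$ maps vectors of weight $m$ to vectors with weights and absolute charges at most $Cm$. Our central elements have weight at most $pC'$, with $C'$ independent of $p$. So for large $p$ we can apply $\iota^{-1}$ to their images. We obtain elements of $\mathsf H\otimes\check{\mathsf H}\otimes\mathsf P$ with the following properties:
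\begin{itemize}
\item their weights and absolute charges are at most $CC'$;
\item they satisfy the bracket relations of the generators of $\mathsf V\otimes\check{\mathsf W}$;
\item they lie in $\mathsf H_i\otimes\check{\mathsf H}_i\otimes\mathsf P$ for each $i$, by Lemma \ref{rankone}(2).
\end{itemize}
The existence of such elements, with $s$ and $\check s$ regarded as invertible unknowns, is expressed by a finite system of polynomial equations with rational coefficients. The system does not depend on $p$. It has solutions in infinitely many characteristics, so it has a complex solution by the Nullstellensatz. Now use \eqref{clW}.
\end{proof}

For a differential field $K$ and $A\in\g(K)$, let $\g_A$ be $\g(K)$ with the connection $\partial+\ad A$. An \emph{oper in canonical form} is a connection with $A=f_0+q$, where $(e_0,h_0,f_0)$ is a principal triple and $q\in\g^{e_0}(K)$.

From now on $K$ is the fraction field of $\mathsf V\otimes\check{\mathsf W}$, and $\overline K$ is its algebraic closure. The Poisson matrix of $\mathsf V$ is $s(\partial+\ad J)$, where the coordinates of $J$ are nonzero multiples of the generators. We call $\partial+J$ the \emph{generic connection}.

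\begin{proposition}\label{gauge}
If a homomorphism $\Psi$ as in Theorem \ref{classical} exists, then $\partial+J$ is gauge equivalent to an oper over $\overline K$.
\end{proposition}

\begin{proof}
The source and target of $\Psi$ both have $n=\dim\g+r$ differential generators. Let $K'$ be the fraction field of the target, and $\mathcal D=K'[\partial]$. Let $H$ and $H'$ be the Poisson matrices of the source and target, and let $D$ be the Fr\'echet derivative of $\Psi$. The master formula \cite{BDK} gives
\begin{equation}\label{master}
\Psi(H)=DH'D^*.
\end{equation}
For an $n\times n$ matrix $Y$ over $\mathcal D$, put $M(Y)=\mathcal D^n/\mathcal D^nY$. Its dimension over $K'$, possibly infinite, is additive in products of matrices.

The algebra $\mathsf W$ consists of the differential polynomials in the coefficients of an oper $f_0+q$. Its Poisson matrix is a multiple of the Dirac reduction of $\partial+\ad(f_0+q)$ \cite{DS,DKV}. That is, it is the Schur complement of the block $[e_0,\g]\to\g/\g^{e_0}$. This block is the isomorphism $\ad f_0$ plus terms of higher principal degree. So it is invertible as a differential operator with polynomial coefficients. Hence, after any substitution for $q$, the module of this Poisson matrix is the adjoint connection of the oper. (Adjoint connections are self-dual.) The Poisson matrix of $\mathsf P$ is invertible. Therefore
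\[
M(\Psi(H))\cong\g_{\Psi(J)}\oplus\check\g_{A_1},\qquad M(H')\cong\g_{A_2}\oplus\check\g_{A_3}
\]
for opers $A_1,A_2,A_3$ over $K'$.

Both modules have dimension $2\dim\g$. By \eqref{master}, $M(D)=M(D^*)=0$. So $D$ is invertible over $\mathcal D$, and the two modules are isomorphic. Invertibility of $D$ says that the differentials of the $\partial^m\Psi(u)$, for generators $u$, form a basis of $\Omega_{K'/\C}$. Hence $\Psi$ is injective and $K'$ is algebraic over $K$. We identify $K'$ with a subfield of $\overline K$.

Let $E$ be a finite-dimensional representation of $\g$, and consider a line in $E\otimes\overline K$ stable under $\partial+J$. Its affine coordinates satisfy equations $\partial z_i=Q_i(z,J)$, with complex polynomials $Q_i$. Suppose they are not all constant. Let $m\ge0$ be the highest order of a derivative of a generator of $K$ on which they depend. Then some left side depends on a derivative of order $m+1$, while no right side does. So the line is constant, and therefore $\g$--stable.

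Applied to exterior powers of $\g$, this shows that $\g_J$ is irreducible over $\overline K$. It is thus isomorphic to $\g_{A_2}$ or $\check\g_{A_3}$. Transporting the Lie bracket gives a horizontal section of $\operatorname{Hom}(\Lambda^2\g_J,\g_J)$. By the same observation this section is constant and $\g$--invariant, so it is a nonzero multiple of the bracket of $\g$. After rescaling, our isomorphism preserves both brackets and connections. It is the composite of a constant isomorphism of Lie algebras and an element of $G(\overline K)$. This element is the required gauge transformation.
\end{proof}

\section{Opers and distinguished nilpotent elements}\label{opers}

Put $\mathfrak b^{[-1]}=\mathfrak b\oplus\bigoplus_i\g_{-\alpha_i}$. Let $E$ be a differential field over $\C$ and $A\in\g(E)$. A \emph{weak oper structure} for $\partial+A$ is a point $gB\in(G/B)(E)$ such that
\[
g^{-1}\partial g+\Ad_g^{-1}A\in\mathfrak b^{[-1]}\otimes E.
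\]
These are the possibly degenerate oper structures of \cite{Ar}.

Weak oper structures specialize. Let $\cO\subset E$ be a valuation ring containing $\C$, such that $\cO$ and its maximal ideal are stable under $\partial$. Let $A\in\g(\cO)$. Since $G/B$ is projective and $G\to G/B$ is locally trivial, we can choose $g\in G(\cO)$. Its reduction is a weak oper structure for the reduction of $A$.

We use a valuation built from iterated logarithmic derivatives, a device familiar from asymptotic differential algebra \cite{ADH}.

\begin{lemma}\label{place}
Let $t$ be a differential indeterminate over a differential field $\mathbf k$ of characteristic zero. Put $t_0=t$ and $t_{n+1}=\partial t_n/t_n$. There is a valuation $v$ on $\overline{\mathbf k\langle t\rangle}$, trivial on $\overline{\mathbf k}$ and with residue field $\overline{\mathbf k}$, such that:
\begin{enumerate}
\item the valuation ring $\cO$ and its maximal ideal are stable under $\partial$;
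\item the values $v(t_n)$ are negative and linearly independent over $\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $t_n$ are algebraically independent, and $\mathbf k\langle t_n\rangle=\mathbf k\langle t_{n+1}\rangle(t_n)$. Expand $\overline{\mathbf k\langle t_n\rangle}$ in Puiseux series in $t_n^{-1}$ over $\overline{\mathbf k\langle t_{n+1}\rangle}$. We have $\partial(ct_n^{-\nu})=(\partial c-\nu t_{n+1}c)t_n^{-\nu}$. So the place $t_n\to\infty$ commutes with $\partial$.

Apply these places successively for $n=0,1,\dots$. An element algebraic over $\mathbf k(t_0,\dots,t_m)$ reaches $\overline{\mathbf k}\cup\{\infty\}$ after $m+1$ steps, and is then unchanged. This defines a place satisfying (1). A nontrivial Laurent monomial in the $t_n$ goes to $\infty$ or $0$, according to the sign of its first nonzero exponent. This gives (2).
\end{proof}

\begin{theorem}\label{nooper}
If the generic connection has a weak oper structure over $\overline K$, then every distinguished nilpotent element of $\g$ is principal.
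\end{theorem}

\begin{proof}
Let $(e,h,f)$ be a triple with $f$ distinguished. It is even \cite{CM}, so it defines a homomorphism $PGL_2\to G$. Let $B_0\subset PGL_2$ have Lie algebra $\C h+\C e$.

\emph{Step 1.} Let $L$ be a differential indeterminate and $(u_j)$ a basis of $\g$. Substitute
\[
J=f+Le+\sum_ju_j/t^{(j)},
\]
with new differential indeterminates $t^{(j)}$. Apply Lemma \ref{place} to each $t^{(j)}$ and each $\check w_j$ in turn, and specialize. We obtain a weak oper structure for $\partial+f+Le$ over $\overline{\C\langle L\rangle}$. Let $\Sigma$ be the finite set of its conjugates over $\C\langle L\rangle$. All of them are weak oper structures.

\emph{Step 2.} Let $E=\C\langle\zeta\rangle$. Regard $\zeta$ as the point $\exp(\zeta f)B_0$ of $\mathbb P^1=PGL_2/B_0$. By the canonical form of $PGL_2$--opers, it has a unique lift $g\in PGL_2(E)$ with $g^{-1}\partial g\in f+Ee$. The coefficient of $e$ is a nonzero multiple of the Schwarzian derivative of $\zeta$. We identify it with $L$. Then $g\Sigma$ consists of weak oper structures for the trivial connection over $\overline E$.

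For $\sigma\in PGL_2(\C)$, let $\sigma^*$ be the differential automorphism of $E$ with $\sigma^*\zeta=\sigma(\zeta)$. By uniqueness, $\sigma^*g=\sigma g$ and $\sigma^*L=L$. Hence every extension $\tilde\sigma$ of $\sigma^*$ to $\overline E$ satisfies
\begin{equation}\label{equiv}
\tilde\sigma(g\Sigma)=\sigma g\Sigma.
\end{equation}

\emph{Step 3.} Put $t=\partial\zeta$ and $\delta=t^{-1}\partial$. Replacing $\partial$ by $\delta$ does not change the weak oper structures of the trivial connection. With respect to $\delta$, we have $E=\C(\zeta)\langle t\rangle$ and $\delta\zeta=1$. Take the valuation $v$ of Lemma \ref{place} for $\delta$ and $\mathbf k=\C(\zeta)$.

We claim that $v|_E$ is invariant under $\sigma^*$. Let $c=d\sigma(\zeta)/d\zeta\in\mathbf k^\times$. Then $\sigma^*t_0=ct_0$ and $\sigma^*\delta=c^{-1}\delta\sigma^*$. If $\sigma^*t_n=u\,t_n$ with $u\in\cO^\times$, then
\[
\sigma^*t_{n+1}=c^{-1}(t_{n+1}+\delta u/u)\in\cO^\times t_{n+1}.
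\]
So $\sigma^*$ preserves every $v(t_n)$. These values are linearly independent, so the value of a polynomial in the $t_n$, or in the $\sigma^*t_n$, is the least value of its monomials. The claim follows.

\emph{Step 4.} All extensions of $v|_E$ to $\overline E$ are conjugate. So we can choose $\tilde\sigma$ preserving $\cO$. Reduce $g\Sigma$ to a finite set $\overline\Sigma\subset(G/B)(\overline{\C(\zeta)})$. For $x\in\overline\Sigma$, let $C_x\subset\mathbb P^1\times G/B$ be the irreducible complex curve with generic point $(\zeta,x)$. By \eqref{equiv}, the group $PGL_2$ permutes these finitely many curves. It is connected, so it preserves each of them.

Fix $x$. The fibre of $C_x$ over the base point of $\mathbb P^1$ is finite and nonempty, so its points are fixed by $B_0$. The $PGL_2$--orbit of such a point is a complete curve, hence equals $C_x$. After changing the choice of $B$, we therefore have
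\[
e,h\in\mathfrak b,\qquad x=\exp(\zeta f)B.
\]
By specialization, $x$ is a weak oper structure for $d/d\zeta$. This says that $f\in\mathfrak b^{[-1]}$.

Suppose that the component of $f$ in some $\g_{-\alpha_i}$ is zero. Then the triple lies in a proper parabolic subalgebra, and so in one of its Levi subalgebras. This is impossible because $f$ is distinguished. Thus all these components are nonzero. By Kostant's theorem \cite{K}, $f$ is regular, that is, principal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Suppose that a homomorphism exists. By Theorem \ref{classical} and Proposition \ref{gauge}, the generic connection has an oper structure over $\overline K$. By Theorem \ref{nooper}, the principal orbit is the only distinguished orbit. Hence $\g$ has type $A_n$, $B_2$ or $B_3$.
\end{proof}

\begin{remark}\label{rational}
Let $\g$ be as in Theorem \ref{main}(2), and fix a bound on the weights and charges of the images of the currents. The levels admitting a homomorphism within this bound form a constructible subset of $\C$. It is contained in $\Q$, so it is finite. In particular, realizations of bounded size cannot exist at infinitely many admissible levels.
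\end{remark}

\begin{thebibliography}{FFFN}

\bibitem[A]{A} D. Adamovi\'c, Realizations of simple affine vertex algebras and their modules: the cases $\widehat{sl(2)}$ and $\widehat{osp(1,2)}$, Comm. Math. Phys. 366 (2019).

\bibitem[ACG]{ACG} D. Adamovi\'c, T. Creutzig, N. Genra, Relaxed and logarithmic modules of $\widehat{\mathfrak{sl}_3}$, Math. Ann. 389 (2024).

\bibitem[AKR]{AKR} D. Adamovi\'c, K. Kawasetsu, D. Ridout, A realisation of the Bershadsky--Polyakov algebras and their relaxed modules, Lett. Math. Phys. 111 (2021).

\bibitem[AKM]{AKM} T. Arakawa, T. Kuwabara, F. Malikov, Localization of affine W-algebras, Comm. Math. Phys. 335 (2015).

\bibitem[AW]{AW} T. Arakawa, W. Wang, Modular affine vertex algebras and baby Wakimoto modules, Proc. Sympos. Pure Math. 92 (2016).

\bibitem[Ar]{Ar} D. Arinkin, Irreducible connections admit generic oper structures, arXiv:1602.08989.

\bibitem[ADH]{ADH} M. Aschenbrenner, L. van den Dries, J. van der Hoeven, \emph{Asymptotic Differential Algebra and Model Theory of Transseries}, Princeton University Press, 2017.

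\bibitem[BDK]{BDK} A. Barakat, A. De Sole, V. Kac, Poisson vertex algebras in the theory of Hamiltonian equations, Jpn. J. Math. 4 (2009).

\bibitem[BK]{BK} A. Belov-Kanel, M. Kontsevich, The Jacobian conjecture is stably equivalent to the Dixmier conjecture, Mosc. Math. J. 7 (2007).

\bibitem[BN]{BN} D. Butson, S. Nair, Inverse Hamiltonian reduction for affine W-algebras in type A, arXiv:2508.18248.

\bibitem[CM]{CM} D. Collingwood, W. McGovern, \emph{Nilpotent Orbits in Semisimple Lie Algebras}, Van Nostrand Reinhold, 1993.

\bibitem[DKV]{DKV} A. De Sole, V. Kac, D. Valeri, Structure of classical (finite and affine) $\mathcal W$-algebras, J. Eur. Math. Soc. 18 (2016).

\bibitem[DL]{DL} G. Dhillon, I. Losev, Affine Harish-Chandra center in positive characteristic, arXiv:2609.23560.

\bibitem[DS]{DS} V. Drinfeld, V. Sokolov, Lie algebras and equations of Korteweg--de Vries type, J. Soviet Math. 30 (1985).

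\bibitem[EL]{EL} P. Erd\H os, J. Lehner, The distribution of the number of summands in the partitions of a positive integer, Duke Math. J. 8 (1941).

\bibitem[FFFN]{FFFN} J. Fasquel, Z. Fehily, E. Fursman, S. Nakatsuka, Connecting affine $\mathcal W$-algebras: a case study on $\mathfrak{sl}_4$, arXiv:2408.13785.

\bibitem[FKN]{FKN} J. Fasquel, V. Kovalchuk, S. Nakatsuka, On Virasoro-type reductions and inverse Hamiltonian reductions for $W$-algebras and $W_\infty$-algebras, arXiv:2411.10694.

\bibitem[FN]{FN} J. Fasquel, S. Nakatsuka, Orthosymplectic Feigin--Semikhatov duality, arXiv:2307.14574.

\bibitem[Fe]{Fe} Z. Fehily, Inverse reduction for hook-type W-algebras, arXiv:2306.14673.

\bibitem[F]{F} E. Frenkel, \emph{Langlands Correspondence for Loop Groups}, Cambridge University Press, 2007.

\bibitem[FB]{FB} E. Frenkel, D. Ben-Zvi, \emph{Vertex Algebras and Algebraic Curves}, second edition, American Mathematical Society, 2004.

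\bibitem[G]{G} N. Genra, Screening operators and parabolic inductions for affine $\mathcal W$-algebras, Adv. Math. 369 (2020), arXiv:1806.04417.

\bibitem[KR]{KR} V. Kac, A. Radul, Poisson structure for restricted Lie algebras, in \emph{The Gelfand Mathematical Seminars, 1996--1999}, Birkh\"auser, 2000.

\bibitem[K]{K} B. Kostant, Lie group representations on polynomial rings, Amer. J. Math. 85 (1963).

\bibitem[Li]{Li} H. Li, Abelianizing vertex algebras, Comm. Math. Phys. 259 (2005).

\bibitem[P]{P} A. Premet, Modular Lie algebras and the Gelfand--Kirillov conjecture, Invent. Math. 181 (2010).

\bibitem[S]{S} A. Semikhatov, Inverting the Hamiltonian reduction in string theory, arXiv:hep-th/9410109.

\bibitem[T]{T} Y. Tsuchimoto, Endomorphisms of Weyl algebra and $p$-curvatures, Osaka J. Math. 42 (2005).

\end{thebibliography}

\end{document}
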